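# Sharp Ricci potential bounds and convergence to Mabuchi solitons for the inverse Monge–Ampère flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a Fano manifold that admits a Mabuchi soliton, we prove that the inverse Monge–Ampère flow from any initial metric converges smoothly and exponentially fast to a soliton, after pull-back by the flow of the soliton vector field. On an arbitrary Fano manifold, we show that the minimum and maximum of the exponential of the Ricci potential converge to algebraic invariants of the manifold. This determines exactly when Perelman's bound on the Ricci potential holds for this flow. On every K-semistable Fano manifold, the Ricci potential, its gradient and its Laplacian tend to zero uniformly, and the diameter stays bounded.

## 1. Introduction

Let $X$ be a Fano manifold of dimension $n$. For a Kähler form $\omega\in2\pi c_1(X)$ put $V=\int\omega^n$, and define the Ricci potential $\rho$ by
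$$\operatorname{Ric}\omega-\omega=i\partial\bar\partial\rho,\qquad \int e^\rho\omega^n=V.$$
The inverse Monge–Ampère flow of Collins–Hisamoto–Takahashi [CHT] is the gradient flow $\dot\phi=1-e^{\rho}$ of the Ding functional. We write $\omega_t,\rho_t$ for the evolving metric and its Ricci potential. The flow decreases the Ricci–Calabi energy
$$R(\omega)=\frac1V\int(e^\rho-1)^2\omega^n.$$
Set $R_X=\inf R$.

The critical points of $R$ are the *Mabuchi solitons* [Ma], the metrics for which $Z=g^{i\bar j}(e^\rho)_{\bar j}\partial_i$ is holomorphic. They give the self-similar solutions of the flow. They include Kähler–Einstein metrics, and they also exist on some manifolds with no Kähler–Einstein metric, such as the blow-up of $\mathbb P^2$ at a point [Ma, Y22].

### Previous results

* [CHT] proved long-time existence. When $X$ is Kähler–Einstein, they proved weak convergence modulo automorphisms. For toric $X$ and invariant initial data, they found the $L^2$ limit of $e^{\rho_t}$ and showed that $\rho_t$ can be unbounded below.
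* Hisamoto [H23] and Xia [X] proved that $R(\omega_t)\to R_X$, together with a moment-weight equality for $R_X$.
* Chu–Darvas–Liu [CDL] constructed the flow on klt Fano varieties and proved $d_1$-convergence in the Kähler–Einstein case.
* When $X$ is Kähler–Einstein, Yao [Y26] proved smooth convergence. Klemyatin [Kl] proved smooth exponential convergence, including for twisted Kähler–Einstein metrics.
* Yao [Y26] asked which of Perelman's estimates hold for this flow, and proved that $\rho_t$ is bounded above on every Fano manifold.
* Lam [L] proved convergence, as a flow of complex structures, for initial data close to a smooth Kähler–Einstein structure, and described the asymptotics.

### New results

The first theorem extends the convergence theorem of [CHT], in the strong form of [Y26, Kl], to Mabuchi solitons. No symmetry of the initial metric is assumed.

**Theorem A.** *Suppose $X$ admits a Mabuchi soliton with vector field $Z$, and let $\sigma_t$ be the flow of $\operatorname{Re}Z$. For every initial metric, $\sigma_t^*\omega_t$ converges exponentially fast in every $C^k$ norm to a Mabuchi soliton with vector field $Z$.*

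*Conversely, on any Fano manifold, if $F_j^*\omega_{t_j}$ converges smoothly to a Kähler metric for some $t_j\to\infty$ and $F_j\in\operatorname{Aut}X$, then the limit is a Mabuchi soliton.*

Its proof uses the next theorem, which needs no stability hypothesis.

**Theorem B.** *For every Fano manifold $X$ there is a compactly supported probability measure $\mu_X$ on $[0,\infty)$, with mean $1$ and variance $R_X$, with the following properties. Let $a_X$ and $b_X$ be the minimum and maximum of its support. For every initial metric:*

1. *The law of $e^{\rho_t}$ under $\omega_t^n/V$ converges weakly to $\mu_X$.*
2. *The extreme values converge:*
$$\lim_{t\to\infty}\min_X e^{\rho_t}=a_X,\qquad \lim_{t\to\infty}\max_X e^{\rho_t}=b_X.$$
*In particular, $\rho_t$ is uniformly bounded if and only if $a_X>0$.*
3. *If $a_X>0$, the metrics $\omega_t$ satisfy the uniform Sobolev inequality (5.2) and have uniformly bounded diameter.*
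4. *We have $a_X\ge1-\sqrt{n(n+2)R_X}$.*

Proposition 4.2 expresses $\mu_X$ through test configurations, so $a_X$ and $b_X$ are algebraic invariants. For toric $X$, [CHT, Theorem 1.4] identifies $\mu_X$ with the law of an explicit piecewise affine function on the moment polytope. Both $a_X>0$ and $a_X=0$ occur there.

**Theorem C.** *A Fano manifold is K-semistable if and only if, for some (equivalently, every) initial metric,*
$$\sup_X\big(|\rho_t|+|\nabla\rho_t|_{\omega_t}+|\operatorname{Scal}(\omega_t)-n|\big)\longrightarrow0.$$
*In this case the diameter of $\omega_t$ is uniformly bounded.*

Thus Perelman's estimates for the Ricci potential, its gradient, the scalar curvature and the diameter hold on every K-semistable Fano manifold, even when its K-polystable degeneration is singular. We do not prove a scalar curvature bound for K-unstable manifolds without a soliton.

**Method.** In general the flow leaves every bounded set of potentials, so estimates relative to a fixed background metric degenerate. We prove Moser–Trudinger and Kołodziej-type estimates relative to the *evolving* metric, with constants depending only on $n$ and $\sup\rho$. Convexity of the Ding functional shows that the flow is almost a geodesic in an $L^2$ sense. Our estimates turn this into pointwise information.

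## 2. Preliminaries

We write metrics on $-K_X$ additively. Thus $e^{-\phi}$ is a volume form, $\omega_\phi=i\partial\bar\partial\phi$, and the difference of two metrics is a function. Let $\mathcal H$ be the space of smooth $\phi$ with $\omega_\phi>0$. Put
$$m_\phi=\frac{\omega_\phi^n}V,\qquad L(\phi)=-\log\int e^{-\phi},\qquad \nu_\phi=e^{L(\phi)-\phi},\qquad u_\phi=e^{\rho_\phi}=\frac{\nu_\phi}{m_\phi}.$$
The Monge–Ampère energy $E$ is concave, with differential $m_\phi$, and
$$E(\phi)-E(\psi)=\frac1{(n+1)V}\sum_{j=0}^n\int(\phi-\psi)\,\omega_\phi^j\wedge\omega_\psi^{n-j}.\tag{2.1}$$
The Ding functional is $L-E$. We use $\Delta f=g^{i\bar j}f_{i\bar j}$ and $\nabla f\cdot\nabla h=\operatorname{Re}(g^{i\bar j}f_ih_{\bar j})$, so that $\operatorname{Scal}=n+\Delta\rho$. We write $x_\pm=\max(\pm x,0)$.

Subtracting $t$ from the potential, we write the flow as
$$\dot\phi_t=-u_t.\tag{2.2}$$
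Set $r(t)=\int u_t^2m_t=1+R(\omega_t)$. Then $\frac d{dt}L(\phi_t)=-r$ and $\dot\rho=\Delta u+u-r$.

We use the following known facts.

**(F1) Geodesics** [Ch, D]. Any $\phi,\psi\in\mathcal H$ are joined by a weak geodesic $(\gamma_s)_{0\le s\le1}$, which is $C^1$ and convex in $s$. Let $\xi=\dot\gamma_0$, so that $\xi\le\psi-\phi$. For $p=1,2$, the $L^p$ path-length metric on $\mathcal H$ satisfies $d_p(\phi,\psi)=\|\xi\|_{L^p(m_\phi)}$. Also
$$E(\psi)-E(\phi)=\int\xi\,m_\phi,\qquad d_1(\phi,\psi)=E(\phi)+E(\psi)-2E(P(\phi,\psi)),$$
where $P(\phi,\psi)$ is the largest psh metric below $\min(\phi,\psi)$.

Define $\delta(\phi,\psi)=E(\phi)-E(P(\phi,\psi))$. These formulas give
$$\delta(\phi,\psi)=\int\xi_-\,m_\phi,\qquad \delta(\psi,\phi)=\int\xi_+\,m_\phi,\tag{2.3}$$
and hence
$$\int(\phi-\psi)_+\,m_\phi\le\delta(\phi,\psi)\le d_1(\phi,\psi)\le d_2(\phi,\psi).\tag{2.4}$$
Replacing $\phi$ by $\phi-c$, for a constant $c$, replaces $\xi$ by $\xi+c$.

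**(F2) Convexity** [Bn]. The functional $L$ is convex along weak geodesics. Thus
$$\int\dot\gamma_0\,\nu_\phi\le L(\psi)-L(\phi)\le\int\dot\gamma_1\,\nu_\psi.$$

**(F3) Existence and contraction.** The flow exists for all time [CHT]. The $d_2$-distance between two solutions $\phi_t,\psi_t$ is non-increasing (see [X, §3]). Indeed, Chen's first variation formula [Ch, Theorem 6] and (F2) give
$$\frac12\frac d{dt}d_2(\phi_t,\psi_t)^2=\int\dot\gamma_0\,\nu_{\phi_t}-\int\dot\gamma_1\,\nu_{\psi_t}\le0.$$

**(F4) Weighted Poincaré inequality** (Futaki; see [CHT, §2]). For real $f$,
$$Q_\phi(f):=\int|\nabla f|^2\nu_\phi-\operatorname{Var}_{\nu_\phi}(f)\ge0.$$
Equality holds exactly when $g^{i\bar j}f_{\bar j}\partial_i$ is holomorphic. Along the flow, $\dot r=-2Q_{\phi_t}(u_t)$.

We also need Yao's estimate, and we recall his short proof. Put
$$\Box=\partial_t-u\Delta,\qquad \mathcal P=\Box-2\nabla u\cdot\nabla,\qquad z=\Delta u+u.$$

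**Lemma 2.1** ([Y26]). *There is $\Lambda\ge1$, depending on the initial metric, such that $u\le\Lambda$ and $\dot\rho\ge-\Lambda$.*

*Proof.* From $\dot u=u(z-r)$ and $\dot g_{i\bar j}=-u_{i\bar j}$ we get
$$\mathcal Pz=z(z-r)+|u_{i\bar j}|^2,\qquad \mathcal Pu=u(u-r)-2|\nabla u|^2.\tag{2.5}$$
Hence $y=z-\frac u{n+1}$ satisfies
$$(\mathcal P+r)y\ge z^2+\frac{(z-u)^2}n-\frac{u^2}{n+1}=\frac{n+1}ny^2\ge0.$$
So $y$ is bounded below, and $\dot\rho=z-r\ge\frac u{n+1}-B$ for some $B\ge1$. If $u$ exceeded $\Lambda=(n+1)B$ at some point, it would blow up there in finite time. ∎

It follows that $r=\int u\,\nu\le\Lambda$. Integrating in time gives, for $s\ge0$,
$$0\le\phi_t-\phi_{t+s}\le\Lambda s,\qquad e^{-\Lambda s}\nu_t\le\nu_{t+s}\le e^{\Lambda s}\nu_t,\tag{2.6}$$
$$se^{-\Lambda s}u_t\le\phi_t-\phi_{t+s}\le se^{\Lambda s}u_{t+s}.\tag{2.7}$$

## 3. Estimates with a moving reference metric

In this section $\phi\in\mathcal H$ is any metric with $u_\phi\le\Lambda$. **The constants $C$ and $c_0$ depend only on $n$ and $\Lambda$.**

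The use of (F2) to prove Moser–Trudinger inequalities goes back to Berman–Berndtsson [BB]. The auxiliary equations are variants of Berman's approximation of envelopes [B19]. The iteration follows the approach of Kołodziej [Ko] and Guo–Phong–Tong [GPT].

**Lemma 3.1.** *For $\psi\in\mathcal H$ and $p\ge1$,*
$$\log\int e^{p(\phi-\psi)_+}\nu_\phi\le\Lambda p^{n+1}\int(\phi-\psi)_+\,m_\psi,\tag{3.1}$$
$$\log\int e^{p(\phi-\psi)_+}\nu_\phi\le(n+1)\Lambda p^{n+1}\delta(\phi,\psi).\tag{3.2}$$

*Proof.* Suppose $w\in\mathcal H$ and $w\le\phi$. By (F2), (2.3) and concavity of $E$,
$$\log\int e^{\phi-w}\nu_\phi=L(\phi)-L(w)\le\Lambda\big(E(\phi)-E(w)\big)\le\Lambda\int(\phi-w)\,m_w.\tag{3.3}$$

Let $v=\phi-\psi$ and $\beta>0$. The Aubin–Yau theorem gives $w\in\mathcal H$ with
$$m_w=e^{\beta(w-\phi)}\big(m_\phi+p^ne^{\beta pv}m_\psi\big).$$
Put $x=\phi-w$ and $y=x-pv$, so that $m_w=e^{-\beta x}m_\phi+p^ne^{-\beta y}m_\psi$.

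At a minimum of $x$ we have $m_w\le m_\phi$, so $x\ge0$. At a minimum of $y$ we have $\omega_w\le p\omega_\psi-(p-1)\omega_\phi\le p\omega_\psi$, so $y\ge0$. Thus $x\ge pv_+$. Moreover,
$$\int x\,m_w\le\int xe^{-\beta x}m_\phi+p^n\int(y+pv_+)e^{-\beta y}m_\psi\le\frac{1+p^n}\beta+p^{n+1}\int v_+m_\psi.$$
Insert this in (3.3) and let $\beta\to\infty$. This proves (3.1).

For (3.2), choose $\psi_j\in\mathcal H$ decreasing to $P(\phi,\psi)$ [BK]. By Dini's lemma, $\epsilon_j=\max(\psi_j-\min(\phi,\psi))_+\to0$. Set $\psi_j'=\psi_j-\epsilon_j$. Then $\phi-\psi_j'\ge(\phi-\psi)_+$, and (2.1) gives
$$\int(\phi-\psi'_j)\,m_{\psi'_j}\le(n+1)\big(E(\phi)-E(\psi_j')\big)\longrightarrow(n+1)\delta(\phi,\psi).$$
Now apply (3.1) to $\psi_j'$. ∎

**Lemma 3.2.** *There is $c_0\in(0,1)$ with the following property. For every smooth $f\ge0$ with $\|f\|_{L^2(\nu_\phi)}\le c_0$, there is $w\in\mathcal H$ with*
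$$\phi-1\le w\le\phi,\qquad m_w>f\nu_\phi.$$

*Proof.* Choose $\beta>0$ so large that $e^{-\beta/2}m_\phi\le c_0\nu_\phi$. No estimate below depends on $\beta$.

By [Yau, Theorem 4], the equation $m_{\phi+h}=e^{F(\cdot,h)}m_\phi$ has a smooth solution if $F$ is smooth, $\partial_hF\ge0$, and $\int e^{F(\cdot,c)}m_\phi=1$ for some constant $c$. Since $\int f\nu_\phi<1$, we can therefore solve
$$m_w=f\nu_\phi+e^{\beta(w-\phi)}m_\phi.$$
The maximum principle gives $v:=\phi-w\ge0$. It remains to show $v\le1$.

All norms below are taken with respect to $\nu_\phi$. Put $q=4n+2$. For $k\ge\frac12$ put
$$v_k=(v-k)_+,\qquad A_k=\int v_k\,m_w,\qquad \theta(k)=\nu_\phi(v>k)^{1/q}.$$
On $\{v>\frac12\}$ we have $m_w\le(f+c_0)\nu_\phi$. Since $\frac12-\frac1q=\frac{2n}q$, Hölder's inequality gives
$$A_k\le2c_0\|v_k\|_q\,\theta(k)^{2n}.\tag{3.4}$$

Any function $y\ge0$ on a probability space satisfies $\|y\|_q\le C_q+\log\int e^y$. Apply this to $y=pv_k$, and use (3.1) with $\psi=w+k$. We get
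$$\|v_k\|_q\le C(p^{-1}+p^nA_k)\qquad\text{for all }p\ge1.$$
Taking $p=1$ and using (3.4) gives $A_k\le2Cc_0(1+A_k)$. So $A_k\le1$ if $c_0$ is small. If $A_k>0$, we may then take $p=A_k^{-1/(n+1)}$, which gives $\|v_k\|_q^{n+1}\le CA_k$. This last inequality is trivial if $A_k=0$. Combining it with (3.4),
$$l\,\theta(k+l)\le\|v_k\|_q\le B\,\theta(k)^2\quad\text{for all }l>0,\qquad B=(Cc_0)^{1/n}.$$

Choose $c_0$ so that $B\le\frac18$. Set $k_0=\frac12$ and $k_{j+1}=k_j+2^{1-j}B$. By induction $\theta(k_j)\le2^{-j}$, while $k_j\le1$. Hence $\theta(1)=0$, that is, $v\le1$. ∎

**Corollary 3.3.** *Let $K\subset X$ be compact, $N>0$ and $0<\eta\le1$. If $N^2\eta^{-2n}\nu_\phi(K)<c_0^2$, there is $w\in\mathcal H$ with $\phi-\eta\le w\le\phi$ on $X$ and $m_w>N\nu_\phi$ on $K$.*

*Proof.* Choose a smooth $f\ge0$ equal to $N\eta^{-n}$ on $K$, with $\|f\|_{L^2(\nu_\phi)}\le c_0$. Let $w'$ be given by Lemma 3.2, and take $w=(1-\eta)\phi+\eta w'$. ∎

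The next estimate is our main tool. Its important feature is that the coefficient of $M$ can be made arbitrarily small.

**Proposition 3.4.** *Let $\psi\in\mathcal H$ satisfy $m_\psi\le e^M\nu_\phi$, with $M\ge0$. Then for every $p\ge1$,*
$$\sup_X(\phi-\psi)\le C\Big(\frac{M+1+\log p}p+p^n\delta(\phi,\psi)\Big).$$

*Proof.* Define $k>0$ by
$$pk=2M+2n\log p+2\log(2/c_0)+(n+1)\Lambda p^{n+1}\delta(\phi,\psi),$$
and let $K=\{\phi-\psi\ge k\}$. By (3.2) and Chebyshev's inequality, $e^{2M}p^{2n}\nu_\phi(K)\le c_0^2/4$. Take $w$ from Corollary 3.3 with $N=e^M$ and $\eta=1/p$.

At a maximum point of $w-\psi$ we have $m_w\le m_\psi\le e^M\nu_\phi$. That point is therefore outside $K$, and there $w-\psi\le\phi-\psi<k$. So $\phi-\psi\le k+1/p$ everywhere. ∎

## 4. The limit law

The comparison of the flow with geodesics in this section is in the spirit of [X, H23]. Put $\epsilon(t)=(r(t)-r(\infty))^{1/2}$, which tends to $0$.

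**Lemma 4.1.** *Let $s>0$, and let $\xi$ be the initial velocity of the geodesic from $\phi_t$ to $\phi_{t+s}$. Then*
$$\|u_t+\xi/s\|_{L^2(m_t)}\le\epsilon(t).$$

*Proof.* Let $\bar r$ be the mean of $r$ on $[t,t+s]$. By (F2), $\int\xi u_t\,m_t\le-s\bar r$. The flow has $d_2$-speed $\sqrt r$, so $\int\xi^2m_t\le s^2\bar r$. Expanding the square gives $\|u_t+\xi/s\|^2\le r(t)-\bar r\le\epsilon(t)^2$. ∎

**Proof of Theorem B(1).** For $\tau\in\mathbb R$ let $U_t(\tau)=\int|u_t-\tau|\,m_t$. By (F1) and Lemma 4.1,
$$\big|U_t(\tau)-s^{-1}d_1(\phi_t-\tau s,\phi_{t+s})\big|\le\epsilon(t)\qquad\text{for all }s>0.$$
Fix $\psi\in\mathcal H$, and let $s\to\infty$ with $t$ fixed. By the triangle inequality, every limit point of $T^{-1}d_1(\psi-\tau T,\phi_T)$ as $T\to\infty$ lies within $\epsilon(t)$ of $U_t(\tau)$. Hence the following limits exist and agree:
$$U(\tau):=\lim_{T\to\infty}T^{-1}d_1(\psi-\tau T,\phi_T)=\lim_{t\to\infty}U_t(\tau).$$
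By (F3), $U$ does not depend on the initial metric.

The laws of $u_t$ are supported in $[0,\Lambda]$. Each weak limit point $\mu$ satisfies $\int|x-\tau|\,d\mu(x)=U(\tau)$, so $\mu=U''/2$ as a distribution. Thus the laws converge to $\mu_X:=U''/2$.

The mean of $\mu_X$ is $1$. Its variance is $\lim R(\omega_t)$, which is at most $R(\omega_0)$ for every initial metric $\omega_0$. So the variance is $R_X$. ∎

From now on write $a=a_X$ and $b=b_X$, so that $0\le a\le1\le b\le\Lambda$. Put
$$\epsilon_1(t)=\epsilon(t)+\int\operatorname{dist}(u_t,[a,b])\,m_t.$$
Then $\epsilon_1(t)\to0$. By (2.3) and Lemma 4.1, **for all $s\ge0$**,
$$\delta(\phi_t-bs,\phi_{t+s})\le s\,\epsilon_1(t),\qquad \delta(\phi_{t+s}+as,\phi_t)\le s\,\epsilon_1(t).\tag{4.1}$$

### Algebraic description

A normal ample test configuration for $(X,-K_X)$ has a Ding invariant $D^{\rm NA}$ and a Duistermaat–Heckman measure $\rm DH$. We use the conventions of [BHJ]. Let $\bar\lambda$, $N^2$ and $\lambda_+$ be the mean, the variance and the maximum of the support of $\rm DH$. We use three known results.

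* Each $\phi\in\mathcal H$ is the origin of an associated geodesic ray. Its initial velocity $\dot\ell$ has law $\rm DH$ under $m_\phi$ [H16]. The Ding functional is convex along it, with limit slope $D^{\rm NA}$ [B16]. Hence $\int\dot\ell\,(u_\phi-1)\,m_\phi\le D^{\rm NA}$.
* We have $\sqrt{R_X}=\max\{0,\sup(-D^{\rm NA}/N)\}$, with the supremum over configurations with $N>0$ [H23]. Since Ding- and K-semistability are equivalent [F], $X$ is K-semistable if and only if $R_X=0$.
* The function $x\mapsto{\rm DH}([x,\infty))^{1/n}$ is concave on $(-\infty,\lambda_+]$ [BHJ, §5].

**Proposition 4.2.** *If $X$ is K-semistable, $\mu_X$ is the Dirac mass at $1$. Otherwise, take any sequence of test configurations with $-D_j^{\rm NA}/N_j\to\sqrt{R_X}$. Let $\mu_j$ be the image of ${\rm DH}_j$ under*
$$x\mapsto1-\sqrt{R_X}\,(x-\bar\lambda_j)/N_j.$$
*Then $\mu_j\to\mu_X$ weakly.*

*Proof.* The first assertion holds because $\mu_X$ has variance $R_X$. For the second, start the $j$-th ray at $\phi_t$. The function $f=1-\sqrt{R_X}(\dot\ell-\bar\lambda_j)/N_j$ has law $\mu_j$, and
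$$\int(u_t-f)^2m_t\le R(\omega_t)+R_X+2\sqrt{R_X}\,D_j^{\rm NA}/N_j.$$
Let $t\to\infty$. The squared $2$-Wasserstein distance between $\mu_X$ and $\mu_j$ is then at most $2R_X+2\sqrt{R_X}D_j^{\rm NA}/N_j$, which tends to $0$. ∎

**Proof of Theorem B(4).** By Proposition 4.2, it suffices to show that every test configuration satisfies $(\lambda_+-\bar\lambda)^2\le n(n+2)N^2$.

For $y\in[0,1]$ put
$$q(y)=\lambda_+-\sup\{x\le\lambda_+:{\rm DH}([x,\infty))^{1/n}\ge y\}.$$
Then $q$ is convex and $q(0)=0$. Under the measure $ny^{n-1}dy$, the function $\lambda_+-q$ has law $\rm DH$.

The linear function $q_0(y)=\frac{n+1}n(\lambda_+-\bar\lambda)y$ has the same mean as $q$. Since $q(y)/y$ is non-decreasing, there is $y_0$ with $(y-y_0)(q-q_0)\ge0$. Therefore $\int(q^2-q_0^2)\ge2\int q_0(q-q_0)\ge0$, and
$$N^2=\operatorname{Var}q\ge\operatorname{Var}q_0=\frac{(\lambda_+-\bar\lambda)^2}{n(n+2)}.\qquad∎$$

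## 5. Proof of Theorem B(2) and B(3)

Weak convergence gives $\liminf\max u_t\ge b$ and $\limsup\min u_t\le a$. We prove the opposite inequalities. For the minimum there is nothing to prove if $a=0$.

### Step 1: $\limsup\max u_t\le b$

Fix $0<\eta<1$ and put
$$K_t=\Big\{x\in X:\max_{0\le s\le1}(\phi_t-\phi_{t+s}-bs)(x)\ge\eta\Big\}.$$
The expression being maximized is $\Lambda$-Lipschitz in $s$. So there are finitely many $s_i\in[0,1]$, independent of $t$, such that the sets $\{\phi_t-\phi_{t+s_i}-bs_i\ge\eta/2\}$ cover $K_t$. By (2.4) and (4.1), each has $\nu_t$-measure at most $2\Lambda\epsilon_1(t)/\eta$. Thus $\nu_t(K_t)\to0$.

For large $t$, Corollary 3.3 gives $w$ with $\phi_t-\eta\le w\le\phi_t$, and with $m_w>e^\Lambda\nu_t$ on $K_t$. We claim that
$$\Psi:=w-\phi_{t+s}-bs<\eta\qquad\text{on }X\times[0,1].$$
Otherwise a maximum point $(x,s)$ of $\Psi$ has $s>0$ and $x\in K_t$. At that point $\partial_s\Psi\ge0$, so $u_{t+s}\ge b\ge1$. Also $\omega_w\le\omega_{t+s}$ there. By (2.6),
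$$m_w\le m_{t+s}=\nu_{t+s}/u_{t+s}\le e^\Lambda\nu_t$$
at $x$, which is a contradiction.

So $\phi_t-\phi_{t+s}\le bs+2\eta$ for $s\in[0,1]$. Taking $s=\sqrt\eta$ in (2.7) gives $u_t\le e^{\Lambda\sqrt\eta}(b+2\sqrt\eta)$ for all large $t$. Let $\eta\to0$.

### Step 2: if $a>0$, then $\rho$ is bounded below

Suppose not. Choose times $T_j$ with
$$M_j:=-\min_X\rho_{T_j}=-\min_{X\times[0,T_j]}\rho\longrightarrow\infty.$$
Set
$$A=\frac{4\Lambda}a,\qquad S_j=\frac{M_j}{2A\Lambda},\qquad t_j=T_j-S_j.$$
Lemma 2.1 gives $M_j\le\Lambda T_j+C$. Since $A\ge4$, we have $t_j\to\infty$. Also $S_j\to\infty$.

On $X\times[0,S_j]$ consider
$$\Psi=\rho_{t_j+s}+A\big(\phi_{t_j+s}-\phi_{t_j}+as/2\big).$$
(A related test function, for bounded potentials, appears in [Kl].) We have
$$\Box\rho=u|\nabla\rho|^2+u-r\ge-\Lambda,\qquad \Box(\phi_{t_j+s}-\phi_{t_j})\ge-(n+1)u.$$
Hence $\Box\Psi\ge\Lambda-(n+1)Au$.

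If $\Psi$ attains its minimum at a point with $s>0$, then $u\ge a/(4n+4)$ there. By (2.6), the minimum is then at least
$$\log\frac a{4n+4}-A\Lambda S_j=\log\frac a{4n+4}-\frac{M_j}2.$$
At $s=0$ we have $\Psi\ge-M_j$. So for large $j$, $\Psi\ge-M_j$ everywhere. Evaluate this at $s=S_j$, at a point where $\rho_{T_j}=-M_j$. We obtain
$$\sup_X\big(\phi_{T_j}+aS_j-\phi_{t_j}\big)\ge aS_j/2.\tag{5.1}$$

On the other hand, (2.6) gives
$$m_{t_j}\le e^{M_j}\nu_{t_j}\le e^{(2A+1)\Lambda S_j}\nu_{T_j}.$$
Apply Proposition 3.4 with $\phi=\phi_{T_j}+aS_j$ and $\psi=\phi_{t_j}$. Using (4.1) and (5.1), and dividing by $S_j$, we get
$$\frac a2\le C\Big(\frac{(2A+1)\Lambda}p+\frac{1+\log p}{pS_j}+p^n\epsilon_1(t_j)\Big).$$
Letting $j\to\infty$ and then $p\to\infty$ contradicts $a>0$.

### Step 3: if $a>0$, then $\liminf\min u_t\ge a$

Fix $s\in(0,1]$. By Step 2 and (2.6), $m_t\le e^M\nu_{t+s}$ with $M$ independent of $t$. Apply Proposition 3.4 and (4.1), and let $t\to\infty$ and then $p\to\infty$. This gives
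$$\limsup_{t\to\infty}\ \sup_X(\phi_{t+s}+as-\phi_t)\le0.$$
By (2.7), $\liminf\min u_t\ge ae^{-\Lambda s}$. Letting $s\to0$ completes the proof of B(2).

### Step 4: Sobolev inequality and diameter

The idea of deriving Sobolev inequalities from Monge–Ampère estimates is due to Guo–Phong–Song–Sturm [GPSS]. Here Lemma 3.2 gives a direct argument.

Assume $a>0$. Let $F\ge0$ be smooth with $\|F\|_{L^{2n}(m_t)}\le1$. Apply Lemma 3.2 to $\phi_t$ and $f=c_0\Lambda^{-1/2}F^n$, and put $h=w-\phi_t\in[-1,0]$. The arithmetic–geometric mean inequality and Step 2 give
$$n+\Delta h\ge n(fu_t)^{1/n}\ge cF,$$
with $c>0$ independent of $t$ and $F$. For any Lipschitz function $\zeta$,
$$\int\zeta^2e^h\Delta h\,m_t=-\int e^h\big(2\zeta\nabla\zeta\cdot\nabla h+\zeta^2|\nabla h|^2\big)m_t\le\int|\nabla\zeta|^2m_t.$$
Thus $\int F\zeta^2m_t\le C\int(|\nabla\zeta|^2+\zeta^2)m_t$. By duality,
$$\|\zeta\|^2_{L^{4n/(2n-1)}(m_t)}\le C\int\big(|\nabla\zeta|^2+\zeta^2\big)m_t.\tag{5.2}$$

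Let $v(l)=m_t(B_{\omega_t}(x,l))$ and $\alpha=1-\frac1{2n}$. For $l\le1$, taking $\zeta=(l-d(x,\cdot))_+$ gives $v(l)\ge c\,l^2v(l/2)^\alpha$. Iterate this inequality. Since $\omega_t$ is smooth, $v(2^{-k})^{\alpha^k}\to1$, and we get $v(1)\ge c'>0$ uniformly in $x$ and $t$. This bounds the number of disjoint unit balls, and hence the diameter. Theorem B is proved. ∎

## 6. Proof of Theorem C

If $\rho_t\to0$ uniformly along one flow, then $R_X=0$, so $X$ is K-semistable.

Conversely, suppose $X$ is K-semistable. Then $a=b=1$. By Theorem B, along every flow $u_t\to1$ uniformly and the diameter is bounded. For the derivatives we adapt the smoothing argument used for the Kähler–Ricci flow in [PSSW]. Constants in this section depend only on $n$.

Put $G=|\nabla u|^2$ and $H=|u_{ij}|^2+|u_{i\bar j}|^2$. The Bochner formula, together with $R_{i\bar j}=g_{i\bar j}+u_{i\bar j}/u-u_iu_{\bar j}/u^2$, gives
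$$\Box G=-uH+2G\Delta u+G^2/u+(3u-2r)G.$$

**The gradient.** Let $\kappa>0$ be small, and let $t_0$ be so large that $|u-1|\le\kappa$ for $t\ge t_0$. Then also $|r-1|\le\kappa$. Since $|\Delta u|\le\sqrt{nH}$,
$$\Box G\le-\tfrac14H+C_1(G+G^2),\qquad \Box(u-1)^2\le6\kappa^2-G.$$
Let $s=t-t_0\in[0,1]$ and $K=1+2C_1$. As long as $sG\le1$ on $X$, we have
$$\Box\big(sG+K(u-1)^2\big)\le6K\kappa^2,$$
and hence $sG\le7K\kappa^2$. If $7K\kappa^2<1$, continuity shows that this holds for all $s\in[0,1]$. Taking $s=1$, we conclude that $\sup_XG\to0$.

**The Laplacian.** Now take $t_0$ so large that also $G\le\kappa^2$ for $t\ge t_0$. By (2.5) and $|\nabla u\cdot\nabla G|\le CG\sqrt H$,
$$|z-1|+|\mathcal Pz|\le C(H+\sqrt H+\kappa),\qquad \mathcal PG\le-\tfrac18H+C\kappa^2.$$
For small $\kappa$ and $s\in[0,1]$ it follows that
$$\mathcal P\big(\pm s(z-1)+G/\kappa\big)\le C(H+\sqrt H+\kappa)-\frac H{8\kappa}\le C'\kappa.$$
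The maximum principle gives $|z-1|\le(C'+1)\kappa$ at time $t_0+1$. So $\Delta u=z-u\to0$ uniformly.

Finally, $|\nabla\rho|^2=G/u^2$ and $\operatorname{Scal}-n=\Delta u/u-G/u^2$. Both tend to $0$ uniformly. ∎

## 7. Proof of Theorem A

We begin with the converse statement. A limit as in the theorem has energy $R_X$. So $R$ is constant along the flow starting from it, and it is a soliton by (F4).

Now let $\phi_*$ be a soliton, with associated $\omega_*,u_*,m_*,\nu_*$. Put $W=\operatorname{Re}Z$ and $r_*=\int u_*^2m_*$.

### Step 1: the modified flow

Let $\mathfrak k$ be the finite-dimensional space of real functions $k$ for which $Z_k=g_*^{i\bar j}k_{\bar j}\partial_i$ is holomorphic. It contains $u_*$ and the constants. For $\chi=\phi_*+h\in\mathcal H$, define the complex-valued function $k^\chi=k+Z_kh$. Then $Z_k=g_\chi^{i\bar j}(k^\chi)_{\bar j}\partial_i$.

The function $\operatorname{div}_{\nu_*}Z_k+k$ is holomorphic, hence constant. Therefore
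$$\operatorname{div}_{\nu_\chi}Z_k=\int k\,\nu_*-k^\chi.\tag{7.1}$$
We also have the classical identities (compare [FM])
$$\int k^\chi\nu_\chi=\int ku_*\,m_*=\int k^\chi u_*^\chi\,m_\chi.\tag{7.2}$$
The first follows by integrating (7.1). For the second, the derivative of the right side in a direction $f$ is $\int(u_*^\chi Z_kf+k^\chi Zf+k^\chi u_*^\chi\Delta f)\,m_\chi$, which vanishes by integration by parts.

Automorphisms act on $\mathcal H$ by pulling back the volume forms $e^{-\chi}$. Put $T_t\chi=\sigma_t^*\chi+r_*t$. This is a one-parameter group of $d_2$-isometries that commutes with the flow. By (7.1), its generator at $\chi=\phi_*+h$ is $u_*+Wh$. In particular, $T_{-t}\phi_*$ solves (2.2).

Apply Theorem B to this solution. It shows that $\mu_X$ is the law of $u_*$. Hence $r_*=1+R_X$ and $a_X=\min u_*>0$. By Theorem B again, $\rho_t$ is uniformly bounded along *every* solution $\phi_t$.

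Write $\chi_t=T_t\phi_t=\phi_*+h_t$. For the rest of the proof, $\omega,u,m,\nu,\Delta$ refer to $\chi_t$. Thus $\omega=\sigma_t^*\omega_t$ and
$$\dot h=u_*+Wh-u,\qquad C^{-1}\le u\le C.\tag{7.3}$$
By (F3), $d_2(\chi_t,\phi_*)=d_2(\phi_t,T_{-t}\phi_*)$ is non-increasing.

### Step 2: uniform estimates

We have $|\log(\nu/\nu_*)|\le2\|h\|_\infty$. So Proposition 3.4 applies to both pairs $(\chi_t,\phi_*)$ and $(\phi_*,\chi_t)$, with $M=C+2\|h\|_\infty$. The $\delta$-terms are bounded by (2.4). We obtain
$$\|h_t\|_\infty\le\frac Cp\|h_t\|_\infty+C_p,$$
where $C$ is independent of $p$ and $t$, and $C_p$ is independent of $t$. Fixing $p$ large bounds $\|h_t\|_\infty$. It follows that $|\log(\omega^n/\omega_*^n)|$ is bounded too.

Let $\Box_W=\partial_t-u\Delta-W$ and $\tau=\operatorname{tr}_{\omega_*}\omega$. We have
$$\partial_t\omega=-i\partial\bar\partial u+\mathcal L_W\omega\le-u(\operatorname{Ric}\omega-\omega)+\mathcal L_W\omega,$$
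and $|\operatorname{tr}_{\omega_*}\mathcal L_W\omega-W\tau|\le C\tau$. The Aubin–Yau inequality states that
$$\Delta\log\tau\ge-B\operatorname{tr}_\omega\omega_*-\tau^{-1}\operatorname{tr}_{\omega_*}\operatorname{Ric}\omega,$$
with $B\ge0$ depending only on $\omega_*$. Together with (7.3), these give
$$\Box_W\log\tau\le Bu\operatorname{tr}_\omega\omega_*+C,\qquad \Box_Wh\ge u\operatorname{tr}_\omega\omega_*-C.$$
At a maximum of $\log\tau-(B+1)h$ on $X\times[0,T]$ with $t>0$, we get $\operatorname{tr}_\omega\omega_*\le C$. The bounds on $h$ and on the volume ratio then give
$$C^{-1}\omega_*\le\omega\le C\omega_*\qquad\text{for all }t.$$

The equation $\Box_Wu=u(u-r)$ is now uniformly parabolic. The Krylov–Safonov theorem gives a uniform Hölder bound for $u$. So on each time slice, $h$ solves a Monge–Ampère equation with bounded Laplacian and uniformly Hölder, uniformly positive right side. By [W], $h$ is bounded in $C^{2,\alpha}$ for some $\alpha>0$.

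Since $\dot h$ is bounded, interpolation shows that $i\partial\bar\partial h$ is also uniformly Hölder in time. Differentiating (7.3) in space and applying Schauder estimates now bounds all derivatives of $h$, uniformly in $t$.

### Step 3: convergence

Choose $t_j\to\infty$ so that $\chi_{t_j+t}$ converges smoothly, locally in $t\in\mathbb R$, to a limit $\hat\chi_t$. This limit solves (7.3) for all real $t$, and $\hat\chi_t-\phi_*$ is uniformly bounded. Each $\hat\chi_t$ has energy $R_X$, so it is a soliton.

Thus $T_{-t}\hat\chi_t$ is a solution of (2.2) on $\mathbb R$ consisting of solitons. By Step 1 and uniqueness, it is self-similar from any starting time onward. Its soliton field $Z'$ is therefore independent of $t$. Let $\sigma'_t$ be the flow of $\operatorname{Re}Z'$. The constant $r_*=1+R_X$ is the same for all solitons, so
$$\hat\chi_t=\sigma_t^*(\sigma'_{-t})^*\hat\chi_0\qquad(t\in\mathbb R).\tag{7.4}$$

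We claim that $Z'=Z$. Choose $l$ with $-lK_X$ very ample. On $H^0(X,-lK_X)$ write $\sigma_t^*=e^{tA}$ and $(\sigma_t')^*=e^{tA'}$. By (7.1), the flow of $\operatorname{Im}Z$ preserves $e^{-\phi_*}$, so it acts unitarily on this space. Hence $A$ is diagonalizable with real eigenvalues. The same holds for $A'$.

Pull-back by an automorphism $F$ is an isometry from the sup norm of $\hat\chi_0$ on sections to that of $F^*\hat\chi_0$. By (7.4) and the bound on $\hat\chi_t-\hat\chi_0$, the matrix $e^{tA}e^{-tA'}$ is bounded on $\mathbb R$. Its entries are finite linear combinations of functions $e^{\lambda t}$ with $\lambda$ real, so they are constant. Hence $A=A'$. The representation is faithful, so $Z=Z'$.

We may now replace $\phi_*$ by $\hat\chi_0$ without changing $T_t$, and we redefine $h$ and $\mathfrak k$ accordingly. Then $d_2(\chi_t,\phi_*)$ is non-increasing and tends to $0$ along $t_j$. So it tends to $0$. By Step 2, $h_t\to0$ in $C^\infty$.

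### Step 4: exponential rate

Let $f=\dot h$. Differentiating (7.3) gives
$$\dot f=Wf+u\Big(\Delta f+f-\int f\nu\Big).$$
Also $\dot m=\mathcal L_Wm-(\Delta u)m$. Integrating by parts,
$$\frac d{dt}\int f^2m=-2Q_{\chi_t}(f).\tag{7.5}$$

We show that $f$ is almost orthogonal to $\mathfrak k$, which is the kernel of $Q_{\phi_*}$. Put $y=\operatorname{Im}(Zh)$. By (7.3), $u_*^{\chi}=u+f+iy$. So (7.2) gives
$$\int k^\chi(f+iy)\,m=0\qquad\text{for all }k\in\mathfrak k.\tag{7.6}$$
For $k=u_*$, the real part of (7.6) reads $\int y^2m=\int f^2m+\int uf\,m$. The first identity in (7.2) gives $\int uf\,m=r_*-r(t)\le0$. Hence $\|y\|_{L^2(m)}\le\|f\|_{L^2(m)}$.

For general $k\in\mathfrak k$, (7.6) now gives
$$\Big|\int kf\,m\Big|\le\int|Z_kh|\,|f+iy|\,m\le C\|k\|_{L^2}\|h\|_{C^1}\|f\|_{L^2}.$$
Since $h\to0$ smoothly, the $L^2(m_*)$-projection $\pi f$ of $f$ onto $\mathfrak k$ has norm $o(\|f\|_{L^2})$.

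By (F4) and Rellich's lemma, $Q_{\phi_*}(f)\ge c\|f-\pi f\|_{H^1}^2$ for some $c>0$. Moreover, $|Q_{\chi_t}(f)-Q_{\phi_*}(f)|=o(\|f\|_{H^1}^2)$. So there is $\lambda>0$ such that, for large $t$,
$$Q_{\chi_t}(f)\ge\lambda\int f^2m.$$
By (7.5), $\|f\|_{L^2}\le Ce^{-\lambda t}$. Interpolation with the bounds of Step 2 gives $\|f\|_{C^k}\le C_ke^{-\lambda t/2}$ for every $k$. Integrating from $t$ to $\infty$ gives the same decay for $h_t$. This proves Theorem A. ∎

## References

[B16] R. Berman, *K-polystability of $\mathbb Q$-Fano varieties admitting Kähler–Einstein metrics*, Invent. Math. 203 (2016).

[B19] R. Berman, *From Monge–Ampère equations to envelopes and geodesic rays in the zero temperature limit*, Math. Z. 291 (2019).

[BB] R. Berman, B. Berndtsson, *Moser–Trudinger type inequalities for complex Monge–Ampère operators and Aubin's "hypothèse fondamentale"*, arXiv:1109.1263.

[Bn] B. Berndtsson, *A Brunn–Minkowski type inequality for Fano manifolds and some uniqueness theorems in Kähler geometry*, Invent. Math. 200 (2015).

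[BK] Z. Błocki, S. Kołodziej, *On regularization of plurisubharmonic functions on manifolds*, Proc. Amer. Math. Soc. 135 (2007).

[BHJ] S. Boucksom, T. Hisamoto, M. Jonsson, *Uniform K-stability, Duistermaat–Heckman measures and singularities of pairs*, Ann. Inst. Fourier 67 (2017).

[Ch] X. X. Chen, *The space of Kähler metrics*, J. Differential Geom. 56 (2000).

[CDL] J. Chu, T. Darvas, Y. Liu, *The inverse Monge–Ampère flow on klt Fano varieties*, arXiv:2610.36414.

[CHT] T. Collins, T. Hisamoto, R. Takahashi, *The inverse Monge–Ampère flow and applications to Kähler–Einstein metrics*, J. Differential Geom. 120 (2022); arXiv:1712.01685.

[D] T. Darvas, *The Mabuchi geometry of finite energy classes*, Adv. Math. 285 (2015).

[F] K. Fujita, *A valuative criterion for uniform K-stability of $\mathbb Q$-Fano varieties*, J. Reine Angew. Math. 751 (2019).

[FM] A. Futaki, T. Mabuchi, *Bilinear forms and extremal Kähler vector fields associated with Kähler classes*, Math. Ann. 301 (1995).

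[GPSS] B. Guo, D. H. Phong, J. Song, J. Sturm, *Sobolev inequalities on Kähler spaces*, arXiv:2311.00221.

[GPT] B. Guo, D. H. Phong, F. Tong, *On $L^\infty$ estimates for complex Monge–Ampère equations*, Ann. of Math. 198 (2023).

[H16] T. Hisamoto, *On the limit of spectral measures associated to a test configuration of a polarized Kähler manifold*, J. Reine Angew. Math. 713 (2016).

[H23] T. Hisamoto, *Geometric flow, multiplier ideal sheaves and optimal destabilizer for a Fano manifold*, J. Geom. Anal. 33 (2023).

[Kl] N. Klemyatin, *A priori estimates for parabolic Monge–Ampère equations on Fano manifolds*, arXiv:2612.05726.

[Ko] S. Kołodziej, *The complex Monge–Ampère equation*, Acta Math. 180 (1998).

[L] S. T. Lam, *Complete asymptotics of the Kähler–Ricci flow on K-semistable Fano manifolds*, arXiv:2612.13494.

[Ma] T. Mabuchi, *Kähler–Einstein metrics for manifolds with nonvanishing Futaki character*, Tohoku Math. J. 53 (2001).

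[PSSW] D. H. Phong, J. Song, J. Sturm, B. Weinkove, *The Kähler–Ricci flow and the $\bar\partial$ operator on vector fields*, J. Differential Geom. 81 (2009).

[W] Y. Wang, *On the $C^{2,\alpha}$ regularity of the complex Monge–Ampère equations*, Math. Res. Lett. 19 (2012).

[X] M. Xia, *On sharp lower bounds for Calabi type functionals and destabilizing properties of gradient flows*, Anal. PDE 14 (2021).

[Y22] Y. Yao, *Mabuchi solitons and relative Ding stability of toric Fano varieties*, Int. Math. Res. Not. (2022).

[Y26] Y. Yao, *Smooth convergence of the inverse Monge–Ampère flow on Fano manifolds*, arXiv:2612.03687.

[Yau] S.-T. Yau, *On the Ricci curvature of a compact Kähler manifold and the complex Monge–Ampère equation, I*, Comm. Pure Appl. Math. 31 (1978).
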